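\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[bookmarks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{quest}[theorem]{Question}

\numberwithin{equation}{subsection}

\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Dist}{\operatorname{Dist}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
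\newcommand{\ep}{\epsilon}
\newcommand{\vp}{\varpi}

\begin{document}

\title{Steinberg Tensor Products Without Good Filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple, simply connected algebraic group in characteristic $p>0$. One half of a conjecture made by Donkin in 1990 asserts that $\St_r\otimes L(\la)$ has a good filtration whenever $\la$ is $p^r$-restricted. This is a theorem for $p\geq 2h-4$, where $h$ is the Coxeter number. We show that it is false in general. For every $r\geq 1$ it fails (i) for $p=2$ in types $B_n$ ($n\geq 5$), $C_n$ ($n\geq 10$), $D_n$ ($n\geq 6$), $E_6$, $E_7$ and $E_8$, and (ii) for $p=3$ in type $C_n$ ($n\geq 7$). In the classical types the counterexamples satisfy $\langle\la,\al_0^\vee\rangle=2p^r$, so the sufficient condition $\langle\la,\al_0^\vee\rangle\leq 2p^r-1$ of Bendel, Nakano, Pillen and Sobaje is sharp.
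\end{abstract}


\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $k$ of characteristic $p>0$. To a dominant weight $\la$ one attaches the induced module $\nabla(\la)$, the Weyl module $\Delta(\la)$ and the simple module $L(\la)$. A filtration with sections $\nabla(\mu)$ is called \emph{good}, one with sections $\Delta(\mu)$ is a \emph{Weyl filtration}, and a module with filtrations of both kinds is \emph{tilting}.

A simple module has a good filtration only when it coincides with the induced module. The situation improves after tensoring with the Steinberg module $\St_r=L((p^r-1)\rho)$. The summands of $\St_r\otimes L(\la)$, for $\la$ in the set $X_r$ of $p^r$-restricted weights, are the standard source of $G$-structures on injective modules for the Frobenius kernel $G_r$.

\subsection{}
In 1990 Donkin conjectured that $\St_r\otimes M$ has a good filtration exactly when $M$ has a \emph{good $(p,r)$-filtration}, that is, a filtration with sections $L(\mu_0)\otimes\nabla(\mu_1)^{(r)}$, where $\mu_0\in X_r$. The implication from good $(p,r)$-filtrations to good filtrations is equivalent to the following statement.

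\begin{conjecture}\label{C:main}
If $\la\in X_r$, then $\St_r\otimes L(\la)$ has a good filtration.
\end{conjecture}

Kildetoft and Nakano \cite{KN} showed that Conjecture~\ref{C:main} follows from Donkin's Tilting Module Conjecture \cite{Don}, which predicts that each indecomposable injective $G_r$-module is the restriction of a tilting module. Andersen \cite{And01} proved Conjecture~\ref{C:main} for $p\geq 2h-2$; see also \cite{KN}. Bendel, Nakano, Pillen and Sobaje \cite{BNPS1} proved it for $p\geq 2h-4$, in rank two, for almost all fundamental weights, and in many cases of rank at most five. They also proved \cite[Proposition 4.3.1]{BNPS1} that, for all $G$ and $p$,
\begin{equation}\label{E:bound}
\langle\la,\al_0^\vee\rangle\leq 2p^r-1\quad\Longrightarrow\quad \St_r\otimes L(\la)\ \text{has a good filtration}.
\end{equation}

The same authors later disproved the Tilting Module Conjecture, and the opposite implication in Donkin's filtration conjecture, for $G_2$ with $p=2$ \cite{BNPS2}. They found counterexamples to the Tilting Module Conjecture in all types other than $A_n$ and $B_2$ \cite{BNPS3}, and proved it for $p\geq 2h-4$ \cite{BNPS4}. These counterexamples leave Conjecture~\ref{C:main} intact: it holds, for instance, for $G_2$ with $p=2$. It is restated in \cite[\S2.3]{BNPS3}, and it is a hypothesis of the criterion in the recent survey \cite[Theorem 3.1.1]{BNPS5}. To our knowledge no exception to it has been found before.

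\subsection{}
We disprove Conjecture~\ref{C:main}. Simple roots are numbered as in Bourbaki.

\begin{theorem}\label{T:five}
In each of the following cases $\la\in X_1$, and $\St_1\otimes L(\la)$ has no good filtration:
\begin{itemize}
\item[(a)] type $B_5$, $p=2$, $\la=\vp_2+\vp_4$;
\item[(b)] type $C_{10}$, $p=2$, $\la=\vp_7+\vp_9$;
\item[(c)] type $D_6$, $p=2$, $\la=\vp_3+\vp_5+\vp_6$;
\item[(d)] type $E_6$, $p=2$, $\la=\vp_2+\vp_3+\vp_5$;
\item[(e)] type $C_7$, $p=3$, $\la=\vp_5+\vp_6+\vp_7$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T:all}
Let $r\geq 1$. Suppose that either
\begin{itemize}
\item[(a)] $p=2$ and $G$ has type $B_n$ $(n\geq 5)$, $C_n$ $(n\geq 10)$, $D_n$ $(n\geq 6)$, $E_6$, $E_7$ or $E_8$; or
\item[(b)] $p=3$ and $G$ has type $C_n$ $(n\geq 7)$.
\end{itemize}
Then there is $\la\in X_r$ such that $\St_r\otimes L(\la)$ has no good filtration. If $G$ is of classical type, $\la$ can be chosen with $\langle\la,\al_0^\vee\rangle=2p^r$.
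\end{theorem}

Thus both directions of Donkin's $(p,r)$-filtration conjecture are false. By (b), Conjecture~\ref{C:main} can fail at a good prime. For the classical groups listed, the bound in \eqref{E:bound} is optimal for every $r$. Finally, by \cite{KN}, the Tilting Module Conjecture fails for $C_n$ with $p=2$ and $n\geq 10$, a case not among those listed in \cite[Theorem 3.2.1]{BNPS5}. We have no counterexample in type $A$, in type $F_4$, or with $p\geq 5$.

\subsection{}
All five weights have the form $\la=p\vp_j-\al_j$. Such weights appear in Jantzen's calculation of first cohomology for $G_1$ \cite{Jan91}, and Frobenius twists of quotients $\Delta(\vp_j)/K$ can extend $L(\la)$. We show that if $\St_1\otimes L(\la)$ has a good filtration, then $K$ embeds in a tilting module whose weights are smaller than $\vp_j$. In the five cases this is impossible.

Two ideas are borrowed. Comparing a non-tilting $\Ext^1_{G_1}$ with submodules of tilting modules is the method of \cite[\S\S3--4]{BNPS3}, where the root systems $C_3$ ($p=3$) and $D_4$ ($p=2$) already occur. Testing whether a primitive vector in a Steinberg tensor product generates a full Weyl module is the method of \cite[\S6]{BNPS1}. The argument of \cite{BNPS3} needs $G$-structures on injective $G_1$-modules, which Conjecture~\ref{C:main} does not provide. We use instead the map to $\g^*\otimes L(\la)$ given by the action of the Lie algebra. The resulting obstruction vanishes for $C_3$ and $D_4$ themselves, but not for suitable larger groups.

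Section 2 fixes notation and proves two lemmas on Weyl filtrations. The obstruction is established in Section 3. In Section 4 we construct the required extensions in ranks three and four and transport them to higher rank. Section 5 contains the proofs of Theorems~\ref{T:five} and \ref{T:all}.

\section{Preliminaries}

\subsection{Notation}
We follow \cite{rags}. All modules are rational and finite-dimensional.
\begin{enumerate}
\item $T$ is a maximal torus, $\Phi$ the root system, $S=\{\al_1,\dots,\al_n\}$ the simple roots, $W$ the Weyl group, and $\al_0$ the highest short root.
\item $\vp_1,\dots,\vp_n$ are the fundamental weights, $\rho$ is their sum, and $\mu\leq\nu$ means $\nu-\mu\in\mathbb NS$. In the classical types we also use the usual coordinates $\ep_1,\dots,\ep_n$.
\item $B=TU$ is the negative Borel subgroup and $B^+=TU^+$ the positive one. A \emph{primitive vector} is a nonzero weight vector fixed by $U^+$.
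\item $\g=\Lie(G)$. For $\beta\in\Phi^+$, $f_\beta\in\g$ is a root vector of weight $-\beta$, and $f_i=f_{\al_i}$.
\item $M^{(r)}$ is the $r$th Frobenius twist of $M$, and ${}^\tau M$ is its contravariant dual.
\item $\chi(\mu)=\ch\Delta(\mu)$, and $\St=\St_1$.
\item For $J\subseteq S$, $G_J$ is the Levi subgroup with root system $\Phi_J$. Its Weyl and simple modules are $\Delta_J(\mu)$ and $L_J(\mu)$.
\end{enumerate}

\subsection{Standard facts}\label{S:facts}
We use the following results.
\begin{itemize}
\item[(F1)] The class of modules with a good filtration is closed under direct summands, tensor products and restriction to Levi subgroups, and likewise for Weyl filtrations \cite{Mat}, \cite[II.4]{rags}. The functor $M\mapsto{}^\tau M$ exchanges the two classes and fixes $\St_r\otimes L(\la)$. So $\St_r\otimes L(\la)$ has a good filtration if and only if it is tilting.

\item[(F2)] The functor $M\mapsto\St_r\otimes M^{(r)}$ is an equivalence onto a sum of blocks of $G$. It sends $\Delta(\mu)$ to $\Delta((p^r-1)\rho+p^r\mu)$, and similarly for $\nabla(\mu)$. Hence $M$ has a good (or Weyl) filtration if and only if $\St_r\otimes M^{(r)}$ has one. For every $N$, the component of $N$ in these blocks is the direct summand $\St_r\otimes\mathcal F_r(N)^{(r)}$, where $\mathcal F_r(N)=\Hom_{G_r}(\St_r,N)^{(-r)}$. See \cite[II.3.19, II.10.4--5]{rags}.

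\item[(F3)] If all weights of $M$ are $\leq\mu$, then $M^J=\bigoplus_{\nu\in\mathbb NJ}M_{\mu-\nu}$ is a $G_J$-summand of $M$, fixed pointwise by the unipotent radical of $G_JB^+$. One has $\Delta(\mu)^J=\Delta_J(\mu)$ and $L(\mu)^J=L_J(\mu)$, and $[\Delta(\mu):L(\nu)]=[\Delta_J(\mu):L_J(\nu)]$ if $\mu-\nu\in\mathbb NJ$. See \cite[II.2.11, II.5.21]{rags}.

\item[(F4)] A primitive vector of weight $\mu$ generates a quotient of $\Delta(\mu)$. If $\nu<\mu$ are dominant, then $\Ext^1_G(L(\nu),L(\mu))\cong\Hom_G(\rad\Delta(\mu),L(\nu))$. See \cite[II.2.12--14]{rags}.
\end{itemize}

\subsection{Weyl filtrations: primitive vectors}
The first lemma detects when primitive vectors generate full Weyl modules.

\begin{lemma}\label{L:weyl}
Let $M$ have a Weyl filtration, and let $v_1,\dots,v_m\in M$ be primitive vectors of weight $\nu$. Suppose there are $B$-homomorphisms $\pi_1,\dots,\pi_m\colon M\to k_\nu$ such that the matrix $(\pi_a(v_b))$ is invertible. Then the map $\Delta(\nu)^{\oplus m}\to M$ defined by the $v_b$ is injective, and its cokernel has a Weyl filtration.

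If $\nu$ is a maximal weight of $M$, this applies to any linearly independent vectors in $M_\nu$.
\end{lemma}

\begin{proof}
Since $\Ext^1_G(\Delta(\mu),\Delta(\mu'))=0$ unless $\mu<\mu'$, the filtration can be reordered to give submodules $M'\subseteq M''\subseteq M$ with the following properties: $M'$ is filtered by modules $\Delta(\mu)$ with $\mu>\nu$; $M''/M'\cong\Delta(\nu)^{\oplus c}$; and $M/M''$ is filtered by modules $\Delta(\mu)$ with $\mu\not\geq\nu$.

As $\nu$ is not a weight of $M/M''$, each $v_b$ lies in $M''$. Each $\pi_a$ vanishes on $M'$, because $\Hom_B(M',k_\nu)=\Hom_G(M',\nabla(\nu))=0$. So the $v_b$ remain independent in $M''/M'$, and the composite $\Delta(\nu)^{\oplus m}\to M''\to\Delta(\nu)^{\oplus c}$ is a split injection. The cokernel of $\Delta(\nu)^{\oplus m}\to M$ is therefore filtered by $M'$, $\Delta(\nu)^{\oplus(c-m)}$ and $M/M''$.

If $\nu$ is maximal, then every nonzero vector of $M_\nu$ is primitive. Moreover, every linear form on $M_\nu$, extended by zero on the other weight spaces, is a $B$-homomorphism to $k_\nu$.
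\end{proof}

\subsection{Weyl filtrations: the coadjoint module}
From now on $\Phi$ is not of type $G_2$.

\begin{lemma}\label{L:adjoint}
The module $\St\otimes\g^*$ is tilting. Let $s\in\St$ be a highest weight vector, let $\al$ be a root such that $(p-1)\rho+\al$ is dominant, and let $0\neq\xi\in(\g^*)_\al$. Then there is a $B$-homomorphism $\pi_0\colon\St\otimes\g^*\to k_{(p-1)\rho+\al}$ with $\pi_0(s\otimes\xi)\neq0$.
\end{lemma}

\begin{proof}
Let $M$ be $\g^*$ or ${}^\tau(\g^*)$. By the tensor identity, $\St\otimes M\cong\ind_B^G(k_{(p-1)\rho}\otimes M)$. Every weight $\mu$ of $M$ satisfies $\langle(p-1)\rho+\mu,\al_i^\vee\rangle\geq p-3\geq-1$ for all $i$. So $R^q\ind_B^G((p-1)\rho+\mu)=0$ for $q>0$, by \cite[II.4.5, II.5.4]{rags}. Hence $\St\otimes M$ has a good filtration in which $\nabla((p-1)\rho+\mu)$ occurs $\dim M_\mu$ times whenever $(p-1)\rho+\mu$ is dominant.

It follows that $\St\otimes\g^*$ is tilting and has $\Delta((p-1)\rho+\al)$ as a section. Therefore
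\[
\Hom_B(\St\otimes\g^*,k_{(p-1)\rho+\al})=\Hom_G(\St\otimes\g^*,\nabla((p-1)\rho+\al))
\]
contains a nonzero element $\pi_0$. Since $s$ generates $\St$ over $B$, the subspace $s\otimes\g^*$ generates $\St\otimes\g^*$ over $B$. So $\pi_0$ is nonzero on $s\otimes\g^*$, and by weights it is nonzero on $s\otimes\xi$.
\end{proof}

\section{An Obstruction to Good Filtrations on $\St\otimes L(\la)$}

\subsection{}\label{S:setup}
Fix an index $j$ and put
\[
\ga=\vp_j,\qquad \la=p\ga-\al_j.
\]
Assume that $\la\in X_1$. This says that $\langle\al_j,\al_i^\vee\rangle\geq1-p$ for all $i$, or equivalently that $(p-1)\rho+\al_j$ is dominant.

\begin{definition}
A proper submodule $K$ of $\Delta(\ga)$ is \emph{admissible} if there is an exact sequence of $G$-modules
\begin{equation}\label{E:ext}
0\to L(\la)\to X\to(\Delta(\ga)/K)^{(1)}\to0
\end{equation}
in which $X$ is generated by a primitive vector $v$ of weight $p\ga$.
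\end{definition}

In this situation $X_\la$ is spanned by $f_jv$. So $f_jv$ is a highest weight vector of $L(\la)$, and in particular it is nonzero.

\subsection{}
The following is the main step.

\begin{theorem}\label{T:obstruction}
Let $K\subset\Delta(\ga)$ be admissible. If $\St\otimes L(\la)$ has a good filtration, then $K$ embeds in a tilting module all of whose weights are strictly smaller than $\ga$.
\end{theorem}

\begin{proof}
Write $L=L(\la)$ and $\nu=(p-1)\rho+p\ga$, and take $X$ and $v$ as in \eqref{E:ext}. The vector $s\otimes v$ is primitive, so it defines a homomorphism
\[
\psi\colon\Delta(\nu)\cong\St\otimes\Delta(\ga)^{(1)}\longrightarrow\St\otimes X.
\]
We first show that $\psi$ is injective.

The Lie algebra acts trivially on $X/L$. Hence there is a $G$-homomorphism
\[
\iota\colon X\to\Hom_k(\g,L)=\g^*\otimes L,\qquad\iota(x)(y)=yx.
\]
Because $\St\cong\St^*$, the module $\St$ is a direct summand of $\St\otimes\St\otimes\St$. So $N=\St\otimes\g^*\otimes L$ is a direct summand of $(\St\otimes\g^*)\otimes\St\otimes(\St\otimes L)$. The last factor is tilting by hypothesis and (F1), and the first by Lemma~\ref{L:adjoint}. Thus $N$ is tilting.

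Choose a basis $\{y\}$ of $\g$ consisting of weight vectors and containing $f_j$. Let $\{y^*\}$ be the dual basis, so that $\iota(v)=\sum_y y^*\otimes yv$. Let $\pi_0$ be given by Lemma~\ref{L:adjoint} for $\al=\al_j$ and $\xi=f_j^*$. Let $\pi_1\colon L\to k_\la$ be the projection onto the highest weight space, which is a $B$-homomorphism. Then $\pi_0\otimes\pi_1\colon N\to k_\nu$ is a $B$-homomorphism. Since $yv$ has weight $\la$ only for $y=f_j$,
\[
(\pi_0\otimes\pi_1)(s\otimes\iota(v))=\pi_0(s\otimes f_j^*)\,\pi_1(f_jv)\neq0.
\]
By Lemma~\ref{L:weyl}, $(1\otimes\iota)\circ\psi$ is injective. Hence so is $\psi$.

The composite of $\psi$ with $\St\otimes X\to\St\otimes(\Delta(\ga)/K)^{(1)}$ takes a highest weight vector to a highest weight vector. It is therefore a nonzero multiple of the natural projection, whose kernel is $\St\otimes K^{(1)}$. Consequently $\psi$ embeds $\St\otimes K^{(1)}$ in $\St\otimes L$. By (F2), $K$ embeds in $\mathcal F_1(\St\otimes L)$, and this module is tilting.

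Let $M$ be the sum of the weight spaces of $\mathcal F_1(\St\otimes L)$ for weights in $\ga+\mathbb Z\Phi$. It is a direct summand, so it is tilting, and it contains $K$. If $\mu$ is a weight of $M$, then $(p-1)\rho+p\mu$ is a weight of $\St\otimes L$. So $p\mu\leq\la=p\ga-\al_j$. As $\ga-\mu\in\mathbb Z\Phi$, this gives $\mu<\ga$.
\end{proof}

For modules of the form $\St\otimes L$, the functor $\mathcal F_1$ gives the Frobenius contraction of $L$ studied in \cite{GK, And18}. We need only its properties listed in (F2).

\subsection{}
Theorem~\ref{T:obstruction} will be applied in the following form.

\begin{corollary}\label{C:test}
Suppose that the dominant weights smaller than $\ga$ have a greatest element $\delta$. Let $K$ be admissible, let $m=\dim K_\delta$, and let $K'$ be the submodule generated by $K_\delta$. If $\St\otimes L(\la)$ has a good filtration, then
\begin{itemize}
\item[(a)] $K'\cong\Delta(\delta)^{\oplus m}$, and hence $m\cdot\dim\Delta(\delta)\leq\dim\Delta(\ga)-\dim L(\ga)$;
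\item[(b)] $K/K'$ embeds in a module with a Weyl filtration all of whose weights are $\leq\delta$.
\end{itemize}
\end{corollary}

\begin{proof}
Embed $K$ in a tilting module $M$ as in Theorem~\ref{T:obstruction}. All weights of $M$ are $\leq\delta$. Apply Lemma~\ref{L:weyl} to a basis of $K_\delta$. It shows that $K'\cong\Delta(\delta)^{\oplus m}$ and that $M/K'$ has a Weyl filtration. The inequality holds because $K\subseteq\rad\Delta(\ga)$.
\end{proof}

\section{Construction of Extensions}

\subsection{}\label{S:general}
Keep the notation of Section~\ref{S:setup}, and let $v$ be a highest weight vector of $\Delta(p\ga)$. The vector $f_jv$ is nonzero and primitive of weight $\la$. Indeed, the only weight above $\la$ is $p\ga$, and the root vector for $\al_j$ sends $f_jv$ to $pv=0$.

Let $Y$ be a nonzero quotient of $\Delta(p\ga)$ in which $f_jv$ becomes zero, and let $\bar v\in Y$ be the image of $v$. We record three observations.
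\begin{itemize}
\item[(i)] The vector $\bar v$ is killed by $\Lie(B^+)$, by $f_\beta$ for every $\beta$ orthogonal to $\ga$, and hence by every $f_i$.
\item[(ii)] A $G$-stable subspace of $\g$ that kills $\bar v$ kills $Y$, since the $G$-translates of $\bar v$ span $Y$.
\item[(iii)] If $\g$ kills $\bar v$, then $Y\cong(\Delta(\ga)/K)^{(1)}$ for a proper submodule $K$. This is automatic when the $f_i$ generate $\Lie(U)$, as they do in the simply laced types and in type $C$ for $p=3$.
\end{itemize}

Let $R$ be the submodule generated by $f_jv$, and put $E=\Delta(p\ga)/\rad R$. By (F4) there is an exact sequence
\begin{equation}\label{E:E}
0\to L(\la)\to E\to Y\to0,\qquad Y=\Delta(p\ga)/R.
\end{equation}
Suppose that $\Ext^1_G(\rad Y,L(\la))=0$. Then $\rad Y$ lifts to a submodule of $E$. Dividing by it gives an extension of $L(p\ga)$ by $L(\la)$. This extension is generated by $v$, so it does not split.

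\begin{proposition}\label{P:low}
Let $G$ have type $C_3$ with $p=3$, or type $B_4$, $C_4$ or $D_4$ with $p=2$. Then there is a non-split exact sequence
\[
0\to L(p\vp_2-\al_2)\to X\to L(p\vp_2)\to0.
\]
\end{proposition}

We do not claim this proposition as new. For $p=2$, all extensions between simple modules in these ranks were computed by Sin \cite{Sin} and Dowd and Sin \cite{DS}; for $C_3$, compare \cite[\S4]{BNPS3}. Short proofs follow.

\subsection{Type $C_3$}
Here $p=3$, $\ga=(1,1,0)$ and $\la=(3,2,1)$ in $\ep$-coordinates. Let $\Sigma(\mu)$ be the sum of the characters of the proper terms in the Jantzen filtration of $\Delta(\mu)$. The sum formula \cite[II.8.19]{rags} reads
\[
\Sigma(\mu)=\sum_{\beta\in\Phi^+}\ \sum_{0<cp<\langle\mu+\rho,\beta^\vee\rangle}\nu_p(cp)\,\chi(s_{\beta,cp}\cdot\mu).
\]
With $\rho=(3,2,1)$ it gives
\begin{align*}
\Sigma(1,1,0)&=\chi(0),\qquad\Sigma(2,1,1)=\chi(1,1,0)-\chi(0),\qquad\Sigma(2,2,2)=0,\\
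\Sigma(3,2,1)&=\chi(2,2,2)+2\chi(2,1,1)-\chi(1,1,0)+\chi(0).
\end{align*}
The four terms in the last line come from $(\beta,cp)=(\ep_1-\ep_3,3)$, $(\ep_1+\ep_2,9)$, $(\ep_1+\ep_3,3)$ and $(\ep_1+\ep_2,3)$, respectively. All other pairs contribute zero.

The first line shows that $\rad\Delta(1,1,0)\cong k$, that $\rad\Delta(2,1,1)\cong L(1,1,0)$, and that $\Delta(2,2,2)$ is simple. Therefore
\[
\Sigma(3,2,1)=\ch L(2,2,2)+2\ch L(2,1,1)+\ch L(1,1,0).
\]
So $k$ is not a composition factor of $\Delta(\la)$, and $\Ext^1_G(k,L(\la))=0$ by (F4). By (iii), the module $Y$ in \eqref{E:E} is the twist of a quotient of $\Delta(1,1,0)$, so $\rad Y$ is $0$ or $k$. Section~\ref{S:general} now gives Proposition~\ref{P:low} in this case. \qed

\subsection{Rank 4 groups}
Let $p=2$. We first work in type $F_4$, with $j=4$, so that $\ga=\vp_4$ and $\la=\vp_3$. Let $\sigma$ be the special isogeny of $F_4$ \cite[\S11]{Ste}. Pullback along $\sigma$ sends $L(\vp_4)$ to $L(\vp_1)$ and $L(\vp_1)$ to $L(2\vp_4)$. The kernel of $\sigma$ is infinitesimal of height one, and its Lie algebra $\mathfrak n$ is generated by the short root vectors.

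The short roots form a root system of type $D_4$ with base
\begin{equation}\label{E:base}
\al_1+\al_2+\al_3,\quad\al_4,\quad\al_3,\quad\al_2+\al_3.
\end{equation}
The four corresponding vectors $f_\beta$ generate all negative short root vectors, since the relevant structure constants are $\pm1$. Three of the roots \eqref{E:base} are orthogonal to $\ga$, and the remaining one is $\al_4$. By (i) and (ii), $\mathfrak n$ kills the module $Y$ in \eqref{E:E}. So $Y$ is the pullback along $\sigma$ of a quotient of $\Delta(\vp_1)$.

The adjoint module $\Delta(\vp_1)$ has just two composition factors, $L(\vp_1)$ and $L(\vp_4)$. Hence $\rad Y$ is $0$ or $L(\vp_1)$. Now $\vp_3-\vp_1=\al_2+2\al_3+\al_4$ lies in the Levi subsystem of type $C_3$. By (F3), $[\Delta(\vp_3):L(\vp_1)]$ is the multiplicity of $k$ in the $14$-dimensional Weyl module $\Delta(\vp_2)$ for $C_3$. That module is simple for $p=2$. So $\Ext^1(L(\vp_1),L(\vp_3))=0$, and Section~\ref{S:general} yields an exact sequence of $F_4$-modules
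\begin{equation}\label{E:F4}
0\to L(\vp_3)\to X\to L(2\vp_4)\to0
\end{equation}
in which $f_4v\neq0$.

Since $p=2$, the group $F_4$ has a subgroup of type $D_4$ with base \eqref{E:base}. It also has a subgroup of type $C_4$, with base $\al_1+\al_2+\al_3$, $\al_4$, $\al_3$, $\al_2$. In both, $\al_4$ is the second simple root, and $\vp_4$ restricts to the second fundamental weight. The $F_4$-modules $L(\vp_4)$ and $L(\vp_3)$ remain simple on these subgroups, because the simple modules with the corresponding highest weights have dimensions $26$ and $246$ for all three groups \cite{Lub}.

The restriction of \eqref{E:F4} to either subgroup does not split. For if it did, $v$ would lie in a Frobenius twist, forcing $f_4v=0$. Passing to simply connected covers proves Proposition~\ref{P:low} for $C_4$ and $D_4$.

Finally, pull the sequence for $C_4$ back along the special isogeny from $B_4$ to $C_4$. This preserves submodule lattices, and it sends $L(2\vp_2)$ and $L(\vp_1+\vp_3)$ to the simple modules with the same labels. That settles type $B_4$. \qed

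\subsection{Higher rank}\label{S:higher}
The weights in Theorem~\ref{T:five} are $\la=p\vp_j-\al_j$, with $j$ as in the following table. The table also specifies a subset $J\subseteq S$, by its indices.

\[
\begin{array}{|c|c|c|c|c|}
\hline
G&p&j&J&\Phi_J\\ \hline
B_5&2&3&\{2,3,4,5\}&B_4\\
C_{10}&2&8&\{7,8,9,10\}&C_4\\
D_6&2&4&\{3,4,5,6\}&D_4\\
E_6&2&4&\{2,3,4,5\}&D_4\\
C_7&3&6&\{5,6,7\}&C_3\\ \hline
\end{array}
\]
In each row, $\al_j$ is the second simple root of $\Phi_J$ in the standard numbering of that system.

\begin{proposition}\label{P:high}
In each of these five cases there is an admissible $K\subset\Delta(\ga)$ such that
\[
\dim K_\mu=\dim\Delta_J(\ga)_\mu-\dim L_J(\ga)_\mu\qquad\text{for all }\mu\in\ga-\mathbb NJ.
\]
\end{proposition}

\begin{proof}
For a subquotient $M$ of $\Delta(p\ga)$, define $M^J$ as in (F3), relative to the weight $p\ga$. The derived group of $G_J$ is simply connected. By Proposition~\ref{P:low} and (F4), there is a $G_J$-submodule $C\subset\Delta_J(p\ga)=\Delta(p\ga)^J$ such that $\Delta_J(p\ga)/C$ is a non-split extension of $L_J(p\ga)$ by $L_J(\la)$.

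Let $N$ be the sum of all $G$-submodules $N'\subseteq\Delta(p\ga)$ with $(N')^J\subseteq C$. The subspace $C$ is stable under $G_JB^+$. So the $G$-submodule it generates is obtained by applying the opposite unipotent radical, and its $J$-part is exactly $C$. Hence $N^J=C$.

Put $X=\Delta(p\ga)/N$. Then $X^J=\Delta_J(p\ga)/C$ has simple socle $L_J(\la)$. By the maximality of $N$, every nonzero submodule of $X$ has nonzero $J$-part, and therefore contains $f_jv$. So $f_jv$ generates a simple submodule of $X$, isomorphic to $L(\la)$. The quotient $Y=X/L(\la)$ satisfies $Y^J\cong L_J(p\ga)$.

We claim that $\g$ kills $\bar v\in Y$. For $D_6$, $E_6$ and $C_7$ this is observation (iii). Consider $B_5$ and $C_{10}$. Since $Y^J$ is a Frobenius twist, $f_\beta\bar v=0$ for all $\beta\in\Phi_J^+$. The stabilizer of $\ga$ in $W$ fixes the line $k\bar v$. Under this stabilizer, each positive root not orthogonal to $\ga$ is conjugate to one of
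\[
\ep_j-\ep_{j+1},\qquad\ep_{j-1}+\ep_j,\qquad\ep_j\ \ (\text{type }B),\qquad 2\ep_j\ \ (\text{type }C).
\]
All of these lie in $\Phi_J^+$. Together with (i), this proves the claim.

Thus $Y\cong(\Delta(\ga)/K)^{(1)}$ with $K$ admissible. The formula for $\dim K_\mu$ follows from $Y^J\cong L_J(p\ga)$ and (F3).
\end{proof}

\section{The Counterexamples}

\subsection{Fundamental Weyl modules}\label{S:data}
In each of our cases the dominant weights below $\ga$ form a chain:
\begin{itemize}
\item in types $C_7$, $C_{10}$ and $D_6$, they are $\vp_{j-2}>\vp_{j-4}>\dots>0$;
\item in type $E_6$, they are $\vp_1+\vp_6>\vp_2>0$;
\item in type $B_5$, they are $\vp_2>\vp_1>0$.
\end{itemize}
Let $\delta$ be the greatest of them. Take $K$ as in Proposition~\ref{P:high}, and put $m=\dim K_\delta$.

Outside type $B_5$, the difference $\ga-\delta$ is the highest short root of $\Phi_J$. So $\delta$ restricts to the zero weight of the derived group of $G_J$. The only other weights of $\Delta_J(\ga)$ are the Weyl conjugates of $\ga$. Hence $m=\dim\Delta_J(\ga)-\dim L_J(\ga)$. This equals $14-13$ for $C_3$, $27-26$ for $C_4$, and $28-26$ for $D_4$. We obtain the last column of the following table.
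\begin{equation}\label{E:table}
\begin{array}{|c|c|c|c|r|r|r|c|}
\hline
G&p&\ga&\delta&\dim\Delta(\ga)&\dim L(\ga)&\dim\Delta(\delta)&m\\ \hline
C_{10}&2&\vp_8&\vp_6&87210&53296&33915&1\\
D_6&2&\vp_4&\vp_2&495&364&66&2\\
E_6&2&\vp_4&\vp_1+\vp_6&2925&1702&650&2\\
C_7&3&\vp_6&\vp_4&2002&1093&910&1\\ \hline
\end{array}
\end{equation}
The dimensions of the Weyl modules come from Weyl's formula. The values $364$ and $1702$ are from L\"ubeck's tables \cite{Lub}.

For type $C_n$, set $\vp_0=0$. Howe duality \cite{AR} (see also \cite{Fou}) states that
\[
[\Delta(\vp_{n-a}):L(\vp_{n-b})]=(T(b):\Delta(a)),\qquad 0\leq a,b\leq n,
\]
where the right side is a Weyl multiplicity in an indecomposable tilting module for $SL_2$. These multiplicities are given by Donkin's formula \cite{Don}.

For $p=2$, the modules $T(2)$, $T(4)$, $T(6)$, $T(8)$, $T(10)$ have Weyl sections with highest weights $\{2,0\}$, $\{4,2\}$, $\{6,4,2,0\}$, $\{8,6\}$, $\{10,8,6,4\}$, respectively. So in type $C_{10}$,
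\[
\chi(\vp_8)=\ch L(\vp_8)+\ch L(\vp_6)+\ch L(\vp_4),\qquad\chi(\vp_6)=\ch L(\vp_6)+\ch L(\vp_4)+\ch k.
\]
For $p=3$, the modules $T(1)$, $T(3)$, $T(5)$, $T(7)$ have Weyl sections $\{1\}$, $\{3,1\}$, $\{5\}$, $\{7,3\}$. So in type $C_7$,
\[
\chi(\vp_6)=\ch L(\vp_6)+\ch L(\vp_4),\qquad\chi(\vp_4)=\ch L(\vp_4)+\ch k.
\]
In both cases $\dim\rad\Delta(\ga)=\dim\Delta(\delta)-1$, which gives the remaining entries of \eqref{E:table}.

\subsection{Types $C$, $D$ and $E$}
We prove parts (b)--(e) of Theorem~\ref{T:five}. Suppose that $\St\otimes L(\la)$ has a good filtration. Corollary~\ref{C:test}(a) gives $m\cdot\dim\Delta(\delta)\leq\dim\Delta(\ga)-\dim L(\ga)$. For the four rows of \eqref{E:table}, this inequality reads
\[
33915\leq33914,\qquad132\leq131,\qquad1300\leq1223,\qquad910\leq909.
\]
Each of these is false. \qed

\subsection{Type $B_5$}
We prove Theorem~\ref{T:five}(a). Here $\ga=\vp_3$ and $\delta=\vp_2$.

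The module $\Delta_J(\ga)$ is the $36$-dimensional adjoint module for $B_4$. Its head $L_J(\ga)$ has dimension $26$; its weights are the long roots, and zero with multiplicity two. The weights $\vp_2$ and $\vp_1$ lie in $\ga-\mathbb NJ$, and they restrict to a short root and to zero, respectively. Proposition~\ref{P:high} gives
\[
\dim K_{\vp_2}=1,\qquad\dim K_{\vp_1}=4-2=2.
\]
Also $\dim K_0\leq\dim\Delta(\vp_3)_0=5$, because $\Delta(\vp_3)$ has the character of $\Lambda^3(k^{11})$.

Suppose that $\St\otimes L(\la)$ has a good filtration. By Corollary~\ref{C:test}, $K'\cong\Delta(\vp_2)$, and $K/K'$ embeds in a module $Q$ with a Weyl filtration and with all weights $\leq\vp_2$. The adjoint module $\Delta(\vp_2)$ has $\vp_1$ as a weight of multiplicity $1$ and zero as a weight of multiplicity $5$. Therefore
\[
(K/K')_{\vp_1}\neq0,\qquad(K/K')_0=0.
\]
The short simple root $\al_5=\ep_5$ is conjugate to $\vp_1$. So $Q$ contains a nonzero vector $u$ of weight $\al_5$ with $f_5u=0$.

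Restrict $Q$ to the subgroup $SL_2$ attached to $\al_5$. By (F1), the restriction has a Weyl filtration. Its weights are at most $\langle\vp_2,\al_0^\vee\rangle=2$, and $u$ has weight $2$. By Lemma~\ref{L:weyl}, $u$ generates a copy of the Weyl module $\Delta(2)$. In that module the lowering operator does not kill the highest weight vector. This contradicts $f_5u=0$. \qed

\subsection{Larger ranks and higher Frobenius kernels}
We prove Theorem~\ref{T:all}. Let $I\subseteq S$ and $\la\in X_1$. Then
\[
(\St\otimes L(\la))^I=L_I((p-1)\rho)\otimes L_I(\la)
\]
is a $G_I$-summand of $\St\otimes L(\la)$, by (F3). If $\St\otimes L(\la)$ has a good filtration, then so does this summand, by (F1). Hence $\St\otimes L(\la)$ has no good filtration whenever the restriction of $\la$ to the derived group of some $G_I$ is one of the weights in Theorem~\ref{T:five}. This applies to the following weights.
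\[
\begin{array}{|l|c|l|c|}
\hline
G&p&\la&\Phi_I\\ \hline
B_n\ (n\geq5)&2&\vp_{n-3}+\vp_{n-1}&B_5\\
C_n\ (n\geq10)&2&\vp_{n-3}+\vp_{n-1}&C_{10}\\
D_n\ (n\geq6)&2&\vp_{n-3}+\vp_{n-1}+\vp_n&D_6\\
E_6,\ E_7,\ E_8&2&\vp_2+\vp_3+\vp_5&E_6\\
C_n\ (n\geq7)&3&\vp_{n-2}+\vp_{n-1}+\vp_n&C_7\\ \hline
\end{array}
\]
In each classical row, $\langle\la,\al_0^\vee\rangle=2p$. This proves the theorem for $r=1$.

For $r>1$, take the weight $p^{r-1}\la\in X_r$. Steinberg's tensor product theorem gives
\[
\St_r\otimes L(p^{r-1}\la)\cong\St_{r-1}\otimes\bigl(\St_1\otimes L(\la)\bigr)^{(r-1)}.
\]
By (F2), this module has no good filtration. In the classical types $\langle p^{r-1}\la,\al_0^\vee\rangle=2p^r$. \qed

\subsection{Remaining cases}
Conjecture~\ref{C:main} holds for $p\geq2h-4$, and it fails for some prime in every family of root systems other than $A_n$, $F_4$ and $G_2$, once the rank is large enough. It holds in type $G_2$ \cite{BNPS1}. We do not know whether rank five is the smallest rank in which it fails.

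In type $A$ every $\Delta(\vp_j)$ is simple, so Theorem~\ref{T:obstruction} gives no information. The Tilting Module Conjecture is expected to hold in type $A$, and for $p\geq h$ in all types \cite[\S4]{BNPS5}. Either statement would imply Conjecture~\ref{C:main} in the same range. Our examples leave the following question open.

\begin{quest}
Is there a group $G$ in characteristic $p\geq5$ and a weight $\la\in X_1$ such that $\St_1\otimes L(\la)$ has no good filtration?
\end{quest}

\end{document}
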